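\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{problem}[equation]{Problem}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}

\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Ep}{\operatorname{Ep}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\scl}{\operatorname{scl}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{Quasimorphisms of symplectic universal lattices}
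\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all homogeneous quasimorphisms of $\Sp(2l,\ZZ[x_1,\ldots,x_k])$, $l\geq2$: they correspond to the measures of total mass zero on the real spectrum compactification of $\RR^k$.
This settles the symplectic case of a question of Mimura and, for $k=1$, gives a closed formula for the stable commutator length.
\end{abstract}

\maketitle

\section{Introduction}

Let $R=\ZZ[x_1,\ldots,x_k]$ and $\Gamma_l=\Sp(2l,R)$. For $l\geq2$ the group $\Gamma_l$ is called a {\it symplectic universal lattice}. It maps onto the elementary symplectic group $\Ep(2l,B)$ of every commutative ring $B$ with $k$ generators.

A {\it quasimorphism} of a group $\Gamma$ is a function $q\colon\Gamma\to\RR$ with finite {\it defect} $D(q)=\sup|q(gh)-q(g)-q(h)|$. It is {\it homogeneous} if $q(g^m)=mq(g)$ for all $m\in\ZZ$. The homogeneous quasimorphisms form a vector space $Q(\Gamma)$, which determines the stable commutator length $\scl$ by Bavard's duality~\cite{Ba}.

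For $k=0$ one has $Q(\Gamma_l)=0$. This follows from Tavgen's bounded generation theorem~\cite{Ta}, and also from the theorem of Burger and Monod on higher rank lattices~\cite{BM}. For $k\geq1$ the strongest earlier result known to us is due to Mimura~\cite[Th.~1.4]{Mi2}.

\begin{thm}\label{mimura}
For $l\geq2$, every quasi-cocycle of $\Gamma_l$ with values in a unitary representation without nonzero invariant vectors is bounded.
\end{thm}

The trivial representation is excluded here. Mimura asked whether $Q(\Gamma_l)=0$, that is, whether $\Gamma_l$ has Monod's property (TT); see \cite[Question~2.9]{Mi2}. He had proved such a vanishing theorem for $\SL(n,A)$, where $A$ is Euclidean and $n\geq6$, in~\cite{Mi1}.

In this paper we compute $Q(\Gamma_l)$ for all $l\geq2$ and all $k$.

Let $\rho$ be the rotation number on the universal cover of $\Sp(2l,\RR)$, normalized so that the rotation of one symplectic plane through the angle $\varphi$ has rotation number $\varphi$. An element $g\in\Gamma_l$ is a map from $X=\RR^k$ to $\Sp(2l,\RR)$. Lifting it to the cover and composing with $\rho$, we get a function $\rho_g\colon X\to\RR$, defined up to an additive constant.

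Let $\cC$ be the uniform closure of the ring of bounded continuous functions on $X$ that are semialgebraic over $\QQ$. Then $\cC=C(Y)$ for a compactification $Y$ of $X$, known as the real spectrum compactification. For $k=1$ it is the segment $[-\infty,+\infty]$. Let $\cM_0(Y)$ be the space of signed Radon measures on $Y$ of total mass zero, with the total variation norm. Every $\rho_g$ belongs to $\cC$, so each $\mu\in\cM_0(Y)$ defines a homogeneous quasimorphism
$$q_\mu(g)=\int_Y\rho_g\,d\mu.$$

\begin{thm}\label{main}
For all $l\geq2$ and $k\geq0$ the map $\mu\mapsto q_\mu$ is a bijection of $\cM_0(Y)$ onto $Q(\Gamma_l)$.
\end{thm}

In particular, $\Gamma_l$ does not have property (TT) for $k\geq1$. This much is easy once the $q_\mu$ are written down, since $\rho_g$ is nonconstant for $g=\sm{x_1}{-1}{1}{0}$. The substance of the theorem is that there are no other quasimorphisms. It has the following consequence, where $\osc\varphi=\sup\varphi-\inf\varphi$.

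\begin{cor}\label{sclCor} Let $l\geq2$.
\begin{enumerate}
\item There is $C=C(k,l)$ such that for all $g\in[\Gamma_l,\Gamma_l]$
$$\frac{\osc\rho_g}{4\pi l}\leq\scl(g)\leq C\osc\rho_g.$$
\item In $\Sp(2l,\ZZ[x])$ the first inequality is an equality.
\end{enumerate}
\end{cor}

Now let $B=R/I$ be any finitely generated commutative ring. Let $X_B\subseteq X$ be its set of real points and $Y_B$ the closure of $X_B$ in $Y$.

\begin{cor}\label{ringCor}
Let $l\geq2$. Every homogeneous quasimorphism of $\Ep(2l,B)$ is induced by $q_\mu$ for a unique $\mu\in\cM_0(Y_B)$. Every $\mu\in\cM_0(Y_B)$ that has mass zero on the closure of each component of $X_B$ occurs. Thus $Q(\Ep(2l,B))$ is zero if $X_B$ is empty, and is isomorphic to $\cM_0(Y_B)$ if $X_B$ is connected.
\end{cor}

Our starting point is the method by which Sinchuk~\cite{Si}, following Dennis, Vaserstein and Stein~\cite{St}, describes the kernel of $\mathrm K_1$-stabilization below the stable range. One factors a group element through the stabilizer of the highest weight vector, restores the factorization after multiplication by each generator, and reads off the Levi component. We count the cost of each step, and we replace the stable rank hypothesis by Suslin's technique of monic polynomials and patching~\cite{Su}. As a result, every quasimorphism of $\Gamma_l$ extends to all $\Gamma_n$. In large rank there is room for transfers along finite ring extensions, and these reduce the problem to real algebra.

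\section{Principal notation}

All rings are commutative and have a unit. A {\it real point} of a ring is a homomorphism to $\RR$. The word ``semialgebraic'' always means ``semialgebraic over $\QQ$''.

\subsection{Symplectic groups}
The module $A^{2n}$ has the symplectic basis $e_1,\ldots,e_n$, $e_{-1},\ldots,e_{-n}$, where $\ip{e_i}{e_{-i}}=1$ for $i>0$. We write $e=e_n$, $e'=e_{-n}$ and identify $\Sp(2n-2,A)$ with the stabilizer of $e$ and $e'$. For $\gamma\in\GL(n,A)$ put $H(\gamma)=\operatorname{diag}(\gamma,(\gamma^{\mathsf T})^{-1})$.

For arbitrary $u\in A^{2n}$ and $a\in A$ the {\it transvection} $T(u,a)$ is the map $v\mapsto v+a\ip uv u$. The {\it length} $\ell_n(g)\leq\infty$ is the least number of transvections with product $g$. It is invariant under conjugation. Each elementary root unipotent is a product of at most three transvections with $u=e_i$ or $u=e_i+e_j$, $i\neq\pm j$.

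By \cite{GMV}, for $n\geq2$ the group $\Sp(2n,\ZZ[y_1,\ldots,y_m])$ is generated by root unipotents. We use this in the following form.

\begin{lemma}\label{spec}
Let $n\geq2$. All specializations of a fixed matrix from $\Sp(2n,\ZZ[y_1,\ldots,y_m])$, over all rings, are products of a bounded number of root unipotents. In particular, this holds for transvections.
\end{lemma}

We also need that $\ell_n$ is bounded on $\Sp(2n,\ZZ)$ for $n\geq2$, see \cite{Ta}.

Suppose that $\ip vz=\ip wz=1$, and put $d=v-w$. The Eichler transformation
\begin{equation}\label{eichler}
E=T(z+d,1)\,T(d,-1)\,T(z,\ip dv-1)
\end{equation}
fixes $z$, acts trivially on $z^\perp/Az$ and sends $v$ to $w$.

A {\it Lagrangian} in a module with a nondegenerate alternating form is a free direct summand $L=L^\perp$. Any basis of $L$ is the first half of a symplectic basis.

\subsection{Quasimorphisms}
The following facts can be found in \cite[Ch.~2]{Ca}. Every quasimorphism $f$ is at bounded distance from its homogenization $\lim f(g^m)/m$, whose defect is at most $2D(f)$. A homogeneous quasimorphism is invariant under conjugation and additive on amenable subgroups. It vanishes on every subgroup on which it is bounded, and it descends to the quotient by a normal subgroup on which it vanishes. If $\operatorname{Hom}(\Gamma,\RR)=0$, then $D$ is a complete norm on $Q(\Gamma)$, and for $g\in[\Gamma,\Gamma]$
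\begin{equation}\label{bavard}
\scl(g)=\sup\{|q(g)|/2 : q\in Q(\Gamma),\ D(q)\leq1\}.
\end{equation}

Let $n\geq2$ and $q\in Q(\Sp(2n,A))$. A short root unipotent is conjugate to its inverse. The square of a long root unipotent is a commutator in a nilpotent subgroup. Hence $q$ vanishes on root unipotents. By Lemma~\ref{spec} it is bounded on transvections, and so vanishes on them. Therefore
\begin{equation}\label{lip}|q(g)|\leq D(q)\,\ell_n(g).\end{equation}

For a real symplectic block matrix $\sm abcd$ the matrix $a+ic$ is invertible. Let $\theta$ be the continuous argument of $\det(a+ic)$ on the universal cover of $\Sp(2n,\RR)$, with $\theta(1)=0$. It is a quasimorphism, and $\rho$ is by definition its homogenization (see~\cite{BG}). The function $\rho$ is continuous and additive under orthogonal sums. It changes sign under conjugation by a map that reverses the sign of the form. Up to sign and a bounded error, $2\theta/\pi$ is the Leray--Maslov index, whose coboundary is the triple Maslov index and has absolute value at most $n$ (see~\cite[Part~I]{LV}). Hence
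\begin{equation}\label{defect}
D(\rho)\leq\pi n,\qquad D(q_\mu)\leq\pi n\|\mu\|\ \text{ on }\Gamma_n.
\end{equation}

For $g\in\Gamma_n$ define $\theta_g\colon X\to\RR$ in the same way as $\rho_g$. Both functions lie in $\cC$. Indeed, $\psi=\exp(i\theta_g)$ is semialgebraic. The sets $\{\psi\neq1\}$ and $\{\psi\neq-1\}$ have finitely many components, so $\theta_g$ is bounded. The graph of $\exp(i\theta_g/m)$ is a component of $\{(x,w):w^m=\psi(x)\}$, hence is semialgebraic, and $\theta_g=m\arcsin\sin(\theta_g/m)$ for large $m$. Finally, $\rho_g$ is the uniform limit of $\theta_{g^m}/m$.

\subsection{Stability conditions}
A {\it semilocalization} $O$ of $R$ is its localization at the complement of a finite union of maximal ideals. The stable rank of $O[t]$ may be large. The next two lemmas take the place of a bound on it.

A tuple of vectors is a {\it frame} if its maximal minors generate the unit ideal. If $(v_1,\ldots,v_r)$ is a frame, the products $\ip{v_i}z$ can be given arbitrary values by the choice of $z$. A tuple over a polynomial ring in $t$ is {\it monic} if the ideal of its maximal minors contains a monic polynomial. Minors are linear in each vector. So a monic tuple stays monic if one of its vectors $\zeta$ is replaced by $p_0+t^N\zeta$, where $p_0$ is fixed and $N$ is large.

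\begin{lemma}\label{homotopy}
Let $\zeta$ be a finite set of new variables, and let finitely many ideals of $R[\zeta]$ of height at least $2$ be given. There is a homomorphism $\omega\colon R[\zeta]\to R[t]$ such that $\omega(x_i)|_{t=1}=x_i$, $\omega(x_i)|_{t=0}=0$, and the image of each ideal contains a monic polynomial.
\end{lemma}
\begin{proof}
Passing to the ideal of leading coefficients with respect to one variable does not decrease the height \cite[Ch.~III, \S3]{La}. Since $\dim\ZZ=1$, each of our ideals contains a polynomial whose lexicographically leading coefficient is $1$. Number all the variables in increasing order of significance. Send the $j$-th one to $t^{N^j}-t+x_it$ if it is $x_i$, and to $t^{N^j}$ otherwise. For large $N$ the chosen polynomials become monic.
\end{proof}

\begin{lemma}\label{position}
Let $\Phi_1,\Phi_2,\Phi_3$ be frames in $O[t]^{2n}$, each of at most $2n-3$ vectors. Suppose that the tuples $(\Phi_j,\zeta)$ are monic. Then there is $p_0$ such that the tuples $(\Phi_j,p_0+t^N\zeta)$ are frames for all large $N$.
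\end{lemma}
\begin{proof}
Let $F$ be the residue field of a maximal ideal of $O$. Let $M_j\subset F[t]^{2n}$ be the saturation of the span of $\Phi_j$ and $\zeta$. It is a direct summand of corank at least $2$. We first find a vector that lies outside all $M_j$ at every closed point of $\operatorname{Spec}F[t]$.

Choose $w\notin\bigcup M_j$. Let $\Sigma_0$ be the finite set of points at which $w$ falls into some $M_j$ or the residue field has at most three elements. Three subspaces of codimension at least $2$ never cover a vector space. So there is $w'$ that avoids all $M_j$ at the points of $\Sigma_0$, and we can also arrange that $w,w'$ are independent modulo each $M_j$ over $F(t)$. They remain independent outside a finite set $\Sigma\supseteq\Sigma_0$. At a point of $\Sigma\setminus\Sigma_0$, at most three values of $\xi$ put $w'+\xi w$ into some $M_j$. Choose $\xi\in F[t]$ that avoids these values and vanishes on $\Sigma_0$. Then $w'+\xi w$ is the required vector.

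Lift these vectors, for all $F$ at once, to $p_0\in O[t]^{2n}$. The ideal of maximal minors of $(\Phi_j,p_0+t^N\zeta)$ becomes the unit ideal in every $F[t]$. For large $N$ it contains a monic polynomial. By Nakayama's lemma it is the unit ideal.
\end{proof}

\subsection{Real algebra}
The first lemma is an integral version of a theorem of Mah\'e~\cite{Ma2}.

\begin{lemma}\label{level}
For every $d$ there is $s(d)$ with the following property. If a finitely generated ring $B$ of dimension at most $d$ has no real points, then $-1$ is a sum of $s(d)$ squares in $B$.
\end{lemma}
\begin{proof}
By the Artin--Lang theorem no residue field of $B$ is formally real. Those of characteristic zero have $2$-cohomological dimension at most $d+2$, so by \cite{OVV} the element $-1$ is a sum of $2^{d+2}$ squares in them. In positive characteristic two squares suffice.

We use induction on $d$, starting from the zero ring. If $B$ is reduced, clearing denominators gives $f^2+\sigma=0$, where $f$ is not a zero divisor and $\sigma$ is a sum of $2^{d+2}$ squares. By induction $1+\sigma'=fb$, where $\sigma'$ is a sum of $s(d-1)$ squares. Then $-1=2\sigma'+\sigma'^2+b^2\sigma$.

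In general we obtain a sum $\sigma$ of boundedly many squares for which $\nu=1+\sigma$ is nilpotent. The series $\sqrt{1-4\nu}$ has integer coefficients, so $1-4\nu=u^2$ for a unit $u$. Hence $-1=(3+4\sigma)u^{-2}$.
\end{proof}

A {\it tower of height $h$} is a ring obtained from $R$ by $h$ successive extensions of the form
\begin{equation}\label{step}
B\subset B'=B[z]/(z^4-pz^2-1),\qquad p\in B.
\end{equation}
Over each real point of $B$ lie two real points of $B'$. At both of them $z^2$ takes the value
$$y(p)=\tfrac12\bigl(p+\sqrt{p^2+4}\bigr),\qquad\text{and}\quad 0<y(p)-\max(p,0)\leq1.$$
A function $f$ on $X$ has {\it depth at most $h$} if some element of a tower of height $h$ takes the value $f(x)$ at every real point over $x$, for all $x\in X$. The tensor product over $R$ of two towers is a tower, and the heights add.

The next lemma is a uniform variant of Mostowski's separation by square roots~\cite{Mo}. It rests on the following theorem of Br\"ocker. For each $k$ there is $r_0$ such that, for every finitely generated field $K/\QQ$ of transcendence degree at most $k$, every clopen set of orderings of $K$ is a union of $r_0$ sets of the form $\{f_1>0,\ldots,f_{r_0}>0\}$, $f_i\in K^\times$. (The stability index of $K$ is bounded by \cite{Br}, and $r_0$ is bounded in terms of it by \cite[Ch.~IV, \S7]{ABR}.)

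\begin{lemma}\label{approx}
For every $\eta>0$ there is $h=h(k,\eta)$ such that each $\varphi\in\cC$ with $0\leq\varphi\leq1$ is uniformly within $\eta$ of a function of depth at most $h$.
\end{lemma}
\begin{proof}
Let $\cL_m$ be the set of functions given by formulas in elements of $R$ that use the operations $+$, $\max$, $\min$ at most $m$ times in total. It is stable under multiplication by nonnegative elements of $R$.

Let $S_0,S_1\subset X$ be disjoint closed semialgebraic sets, and let $Z$ be a closed subvariety of $\mathbb A^k_\QQ$, possibly reducible. We claim that some $F\in\cL_m$ is positive on $S_1\cap Z(\RR)$ and negative on $S_0\cap Z(\RR)$, where $m$ depends only on $k$ and $\dim Z$.

For empty $Z$ this is clear. Otherwise apply Br\"ocker's theorem to the sets of orderings defined by $S_1$ in the function fields of the components of $Z$. The product of these fields is the total ring of fractions of $\QQ[Z]$. Clearing denominators by squares, we find $f_{ij}\in R$, $1\leq i,j\leq r_0$, and a closed $Z'\subset Z$ of smaller dimension with the following property. On $Z(\RR)\setminus Z'(\RR)$ the function $G=\max_i\min_jf_{ij}$ is positive at the points of $S_1$ and negative at all other points.

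Let $w\in R$ be a sum of squares with real zero set $Z'(\RR)$, and let $F'$ be the function that induction provides for $Z'$. The function $wG$ has no zeros on the closed set
$$Z(\RR)\cap\bigl((S_1\cap\{F'\leq0\})\cup(S_0\cap\{F'\geq0\})\bigr).$$
By \cite[Prop.~2.6.2]{BCR}, on this set $|F'/wG|<P$ for some $P=N(1+\sum x_i^2)^N$. Then $F=F'+PwG$ proves the claim.

Take $Z=\mathbb A^k_\QQ$. After one more multiplication by such a $P$ we have $|F|\geq1$ on $S_0\cup S_1$. Then $\min(\max(F,0),1)$ equals $0$ on $S_0$ and $1$ on $S_1$.

We may assume that $\varphi$ is semialgebraic. Fix an integer $r>2/\eta$. Add up the functions just constructed for $S_0=\{\varphi\leq j/r\}$ and $S_1=\{\varphi\geq(j+1)/r\}$, $0\leq j<r$. We get $U\in\cL_m$ with $|U-r\varphi|\leq1$, where $m=m(k,r)$. For a positive integer $N$ we have $NU\in\cL_m$. In its formula replace $\max(p,p')$ by $p'+y(p-p')$ and $\min(p,p')$ by $p-y(p-p')$. The resulting function $U_N$ has depth at most $m$, and $|U_N-NU|\leq m$. Since $p\,y(-p)\to1$ as $p\to+\infty$, the functions $y(-Nr)U_N$ converge uniformly to $U/r$. They have depth at most $m+1$.
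\end{proof}

\section{Proof of the main results}

The first step is a quantitative form of surjective and injective stability. Note that it requires no relation between the rank and the number of variables.

\begin{prop}\label{stab} Let $n\geq l\geq2$.
\begin{enumerate}
\item[(a)] Every $g\in\Gamma_n$ can be written as $g=h\varepsilon$, where $h\in\SL(2,R)$ and $\ell_n(\varepsilon)$ is bounded in terms of $n$ and $k$.
\item[(b)] For $g\in\Gamma_l$ the length $\ell_l(g)$ is bounded in terms of $\ell_n(g)$, $n$ and $k$.
\end{enumerate}
\end{prop}

\begin{rem}
Bounded reduction as in (a) is due to Vaserstein~\cite{Va}; see \cite{Gv} for the orthogonal case. We prove it because it comes out of the argument for (b).
\end{rem}

\begin{lemma}\label{patch}
Let $n\geq2$, $0\leq m<n$ and $g(t)\in\Sp(2n,R[t])$. Suppose that for every semilocalization $O$ one has $g(t)=h(t)\varepsilon(t)$ with $h(t)\in\Sp(2m,O[t])$ and $\ell_n(\varepsilon(t))\leq L$ over $O[t]$. Then $g(1)=h\,g(0)\,\varepsilon$, where $h\in\Gamma_m$ and $\ell_n(\varepsilon)$ is bounded in terms of $n,k,L$.
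\end{lemma}
\begin{proof}
Let $w(\xi)$ be the product of $L$ transvections whose parameters form a tuple $\xi$ of independent variables. For large $M$ the matrix
$$w(\alpha/\sigma)^{-1}\,w(\alpha/\sigma+\sigma^M\beta)$$
has entries in $\ZZ[\sigma,\alpha,\beta]$. By Lemma~\ref{spec} its specializations have length at most some $L_0=L_0(n,L)$.

Fix $O$ and write $\varepsilon(t)=w(\xi(t))$. Choose $s\in R$, invertible in $O$, that clears the denominators of $\xi(t)$ and of $h(t+t')h(t)^{-1}$. Put $s_O=s^{M+1}$. If $b,b'\in R$ are congruent modulo $s_O$, then in the identity
\begin{equation}\label{move}
g(b')=\bigl(h(b')h(b)^{-1}\bigr)\cdot g(b)\cdot\bigl(\varepsilon(b)^{-1}\varepsilon(b')\bigr)
\end{equation}
the first factor lies in $\Gamma_m$, and the last has length at most $L_0$ over $R$.

Choose $s_1,s_2,\ldots$ among the $s_O$ so that $s_{i+1}$ lies in no minimal prime over $(s_1,\ldots,s_i)$. To do this, semilocalize at one maximal ideal above each of these primes. Since $\dim R=k+1$, at most $k+2$ steps give a relation $\sum s_ic_i=1$. Apply \eqref{move} to the consecutive partial sums of this relation.
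\end{proof}

Let $n=l+1\geq3$ and let $A$ be any ring. For a unimodular $v\in A^{2n}$ put $W_v=v^\perp/Av$. If $\ip vz=1$, then both $W_v$ and $W_z$ are identified with $\{v,z\}^\perp$. So a vector $z$ with $\ip vz=\ip wz=1$ defines an isometry
$$\tau^z_{v,w}\colon W_v\to W_z\to W_w.$$
It is the map induced by \eqref{eichler}. Every space $W_v$ that we meet is linked to $W_e=A^{2l}$ by such isometries. The distance between two isometries $\phi,\phi'$ with the same source and target is $\ell_l(\phi^{-1}\phi')$. It is invariant under composition on either side. We write $\phi\approx\phi'$ if it is bounded in terms of $l$ alone.

\begin{lemma}\label{square}
\begin{enumerate}
\item[(a)] If $(v,w)$ is a frame, then up to $\approx$ the isometry $\tau_{v,w}=\tau^z_{v,w}$ does not depend on $z$. In particular, $\tau_{w,v}\tau_{v,w}\approx1$.
\item[(b)] If $(u,v,w)$ is a frame, then $\tau_{v,w}\tau_{u,v}\approx\tau_{u,w}$.
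\item[(c)] Let $(v,u,p)$ be a frame, $s=T(u,a)$, and let $\bar s\colon W_v\to W_{sv}$ be the induced map. Then $\bar s\,\tau_{p,v}\approx\tau_{p,sv}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $z,z'$ be two choices. After a symplectic change of basis, $v=e$ and $z=e'$. The condition $\ip wz=1$ fixes one coordinate of $w$. Let $b_i$ be the standard basis of $e^\perp$. Since $(v,w)$ is a frame, the functional $r=\ip w{\cdot}$ maps $e^\perp$ onto $A$. Its kernel on $e^\perp$ is therefore spanned by the vectors $r(b_i)b_j-r(b_j)b_i$, and it contains $z'-z$. Thus
$$z'=z+\sum_{i<j}c_{ij}\bigl(r(b_i)b_j-r(b_j)b_i\bigr).$$
Regard the $c_{ij}$ and the remaining coordinates of $w$ as independent variables. The equalities $\ip v{z'}=\ip w{z'}=1$ then hold identically. So $(\tau^z_{v,w})^{-1}\tau^{z'}_{v,w}$ is a specialization of a fixed symplectic matrix of size $2l$ over a polynomial ring over $\ZZ$, and Lemma~\ref{spec} applies.

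(b) One $z$ serves for all three pairs and gives an equality.

(c) Choose $z$ with $\ip vz=\ip pz=1$ and $\ip uz=0$. Then $s$ fixes $z$ and induces a transvection of $W_z$. Hence $\bar s\,\tau^z_{p,v}$ and $\tau^z_{p,sv}$ are at distance at most $1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{stab}]
(a) Let $\zeta$ be a vector of new variables. The ideals of maximal minors of $(e,\zeta)$ and $(ge,\zeta)$ have height at least $2$, because this is so in every fibre over $\operatorname{Spec}R$. Apply Lemma~\ref{homotopy} and put $g(t)=\omega(g)$. Then $g(1)=g$, and $g(0)\in\Sp(2n,\ZZ)$ has bounded length.

Over any $O[t]$, Lemma~\ref{position} gives $p$ such that $(e,p)$ and $(g(t)e,p)$ are frames. Two transformations \eqref{eichler} take $e$ to $p$ and then to $g(t)e$. A third one, with $z=-e$, adjusts the image of $e'$. We obtain the factorization
\begin{equation}\label{factor}
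g(t)=E_1E_2\cdot E_3h(t),\qquad h(t)\in\Sp(2n-2,O[t]),
\end{equation}
in which $E_3h(t)$ fixes $e$. As $\ell_n(h(t)^{-1}g(t))\leq9$, Lemma~\ref{patch} reduces $g$ to $\Gamma_{n-1}$ at bounded cost. Repeat until $\Gamma_1=\SL(2,R)$ is reached.

(b) We may assume that $n=l+1$. We follow the Levi component of \eqref{factor} along a word for $g$. By Lemma~\ref{spec} and the identity
$$T(e,a)=T(e',-1)\,T(e-e',a)\,T(e',1),$$
we have $g=s_1\cdots s_L$, where $L$ is bounded in terms of $\ell_n(g)$ and $n$, and each $s_i$ is a transvection along a vector that forms a frame with $e$. Put $g_i=s_1\cdots s_i$ and $v_i=g_ie$, so that $v_0=v_L=e$. Then $g_i=T(u_i,a_i)g_{i-1}$, where $(v_{i-1},u_i)$ is a frame.

Let $\zeta_1,\ldots,\zeta_L$ be vectors of new variables. The ideals of maximal minors of all triples $(v_{i-1},u_i,\zeta_i)$ and $(v_j,\zeta_i,\zeta_{i+1})$ have height at least $2$. Apply the homomorphism $\omega$ of Lemma~\ref{homotopy} to all the data, keeping the notation. These triples become monic.

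Fix $O$. Using Lemma~\ref{position}, choose successively $p_i=p_{i,0}+t^{N_i}\zeta_i$ over $O[t]$ so that
$$(v_{i-1},u_i,p_i),\qquad(e,p_{i-1},p_i),\qquad(v_{i-1},p_{i-1},p_i)$$
are frames. For $i=1$ only the first condition is imposed. We take $N_i$ so large that the triples $(v_j,p_i,\zeta_{i+1})$ are monic, which makes the next choice possible.

Let $\bar g_i\colon W_e\to W_{v_i}$ be induced by $g_i$. By Lemma~\ref{square}(b), for $i>1$
$$\tau_{p_{i-1},v_{i-1}}\,\tau_{e,p_{i-1}}\approx\tau_{p_i,v_{i-1}}\,\tau_{e,p_i}.$$
By Lemma~\ref{square}(c), composing the right hand side with the map induced by $T(u_i,a_i)$ gives $\tau_{p_i,v_i}\tau_{e,p_i}$, up to $\approx$. Also $\bar g_0=1\approx\tau_{p_1,e}\tau_{e,p_1}$. By induction the distance from $\bar g_i$ to $\tau_{p_i,v_i}\tau_{e,p_i}$ is at most $ci$ for $i\geq1$, where $c$ depends only on $l$.

For $i=L$ we have $\bar g_L=\omega(g)$ and $\tau_{p_L,e}\tau_{e,p_L}\approx1$. So $\ell_l(\omega(g))$ is bounded over $O[t]$, uniformly in $O$. Lemma~\ref{patch}, applied in $\Sp(2l,R[t])$ with $m=0$, completes the proof.
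\end{proof}

A {\it stable quasimorphism over a ring $B$} is a function $q$ on $\bigcup_n\Sp(2n,B)$ with two properties. Its restriction to each $\Sp(2n,B)$ is a homogeneous quasimorphism, whose defect we denote by $D_n(q)$. And it vanishes on every element that preserves a Lagrangian. Such a $q$ can be evaluated on the isometries of any module with a symplectic basis, and it is additive under orthogonal sums.

If a nondegenerate symmetric form $\beta$ on $B^2$ has an isotropic basis vector $b$, then $B^{2n}\otimes b$ is a Lagrangian in $B^{2n}\otimes\beta$. Hence
\begin{equation}\label{metabolic}
q(g\otimes1_\beta)=0\quad\text{for all }g\in\Sp(2n,B).
\end{equation}

\begin{lemma}\label{extend}
Let $l\geq2$. Every $q\in Q(\Gamma_l)$ has a unique extension to an element of $Q(\Gamma_n)$ for each $n\geq l$. These extensions form a stable quasimorphism over $R$.
\end{lemma}
\begin{proof}
By Proposition~\ref{stab}(a) there is a map $h\colon\Gamma_n\to\Gamma_l$, equal to the identity on $\Gamma_l$, with $\ell_n(h(g)^{-1}g)$ bounded. Then $h(gg')^{-1}h(g)h(g')$ has bounded length in $\Gamma_n$, and by (b) also in $\Gamma_l$. By \eqref{lip}, $q\circ h$ is a quasimorphism. Its homogenization extends $q$. The difference of two extensions is bounded, hence zero.

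The stabilizer of a Lagrangian is conjugate to the product of $H(\GL(n,R))$ and a unipotent group of bounded length. So it remains to show that $\chi=q\circ H$ vanishes. We compare a matrix with its companion matrix, in the spirit of Almkvist~\cite{Al}.

The powers of a block triangular matrix differ from the powers of its diagonal part by factors of bounded length. Hence $\chi$ is additive on short exact sequences of finite free $R$-modules with an automorphism. We view these as $R[t]$-modules.

Let $\gamma,\gamma'\in\SL(n,R)$ differ only in the $j$-th column, and let $f,f'$ be their characteristic polynomials. Let $\Delta$ be the identity matrix with the $j$-th diagonal entry replaced by $f$. By Cramer's rule
$$(t-\gamma')\Delta=(t-\gamma)\Delta',$$
where $\Delta'$ is a polynomial matrix that agrees with the identity outside the $j$-th column and has $j$-th diagonal entry $f'$. The two sides give two filtrations of one cokernel, and so
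$$\chi(\gamma')+\chi(R[t]/f)=\chi(\gamma)+\chi(R[t]/f').$$
For $n\geq3$ the group $\SL(n,R)$ is generated by elementary matrices~\cite{Su}. Hence $\chi(\gamma)-\chi(R[t]/f)$ is constant on it. The companion matrix of $f$ is a signed permutation matrix times $n-1$ elementary ones. So $\chi$ is bounded on $\SL(n,R)$ and vanishes there. This group has index two in $\GL(n,R)$, whence $\chi=0$.
\end{proof}

Next we use a Scharlau transfer. For an extension \eqref{step} let $\lambda\colon B'\to B$ be the coefficient of $z^2$ in the basis $1,z,z^2,z^3$. In the basis $1,z^2,z,z^3-pz$ the form $\beta(b,b')=\lambda(bb')$ has the matrix
\begin{equation}\label{gram}\sm011p\oplus\sm1001.\end{equation}
Composing the symplectic form of $B'^{2n}$ with $\lambda$ gives the $B$-module $B^{2n}\otimes\beta$, and Lagrangians remain Lagrangians. We obtain homomorphisms $\tr\colon\Sp(2n,B')\to\Sp(8n,B)$, defined up to conjugacy. Their composite along a tower is also denoted by $\tr$.

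\begin{lemma}\label{transfer}
A stable quasimorphism $q$ over $R$ extends to a stable quasimorphism $q'$ over any tower of height $h$, with $D_n(q')\leq D_{4^hn}(q)$.
\end{lemma}
\begin{proof}
For one step put $q'=\frac12q\circ\tr$. If $g\in\Sp(2n,B)$, then $\tr g=g\otimes1_\beta$, and $q(\tr g)=2q(g)$ by \eqref{metabolic} and \eqref{gram}.
\end{proof}

The use of Clifford matrices in the next lemma is familiar from the theory of signatures, cf.~\cite{Ma1}.

\begin{lemma}\label{noZeros}
Let $q$ be a stable quasimorphism over $B$ and $g=\sm abcd\in\SL(2,B)$. If $-1$ is a sum of $s$ squares in $B/aB$, then $|q(g)|\leq D_m(q)/m$, where $m=2^{s+1}$.
\end{lemma}
\begin{proof}
Put $g^-=\sm a{-b}{-c}d$. By \eqref{metabolic} for the form $\operatorname{diag}(1,-1)$ we have $q(g^-)=-q(g)$.

The regular representation of the Clifford algebra gives $s$ anticommuting symmetric integer matrices $J_i$ of size $2^s$ with $J_i^2=1$. If $\sum b_i^2=-1$ in $B/aB$, then $J=\sum b_iJ_i$ is symmetric and $J^2=-1$. By Whitehead's lemma $\operatorname{diag}(J,J^{-1})$ is a product of elementary matrices. So it lifts to $P\in\GL(m,B)$, and $P^{\mathsf T}P\equiv-1\pmod a$.

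The first block column of $H(P)^{-1}g^{\oplus m}H(P)$ is $(a,\,cP^{\mathsf T}P)$. Left multiplication by $\sm10S1$, for a suitable symmetric $S$, turns it into $(a,-c)$. This is the first block column of $(g^-)^{\oplus m}$. Therefore
$$\sm10S1H(P)^{-1}g^{\oplus m}H(P)=(g^-)^{\oplus m}\sm1{S'}01$$
for some symmetric $S'$, and $|mq(g)-mq(g^-)|\leq2D_m(q)$.
\end{proof}

Write $\varepsilon(a,b)=\sm1{-a}01\sm10b1\sm1{-a}01$. We lift it to the universal cover of $\SL(2,\RR)$ along the path $\varepsilon(sa,sb)$, $0\leq s\leq1$. For $0\leq\varphi\leq1$ the element $\varepsilon(\tan(\varphi/2),\sin\varphi)$ is the rotation through $\varphi$, and its lift has rotation number $\varphi$.

Now let $\varphi\in\cC$, $0\leq\varphi\leq1$, and $\delta>0$. By Lemma~\ref{approx} there are a tower $B$, whose height depends only on $k$ and $\delta$, and $a,b\in B$ that are within $\delta$ of $\tan(\varphi/2)$ and $\sin\varphi$ at all real points. We call $\varepsilon(a,b)\in\SL(2,B)$ a {\it $\delta$-rotation through $\varphi$}. The height can be increased at will by adding steps with $p=0$.

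\begin{lemma}\label{bounded}
For all $n\geq2$ and $M$, a stable quasimorphism $q$ over $R$ is bounded on $\{g\in\Gamma_n:\osc\rho_g\leq M\}$.
\end{lemma}
\begin{proof}
By \eqref{lip} and \eqref{defect}, multiplication by an element of bounded length changes both $q(g)$ and $\osc\rho_g$ by a bounded amount. So by Proposition~\ref{stab}(a) we may assume that $g\in\SL(2,R)$ and $0\leq\theta_g\leq m$, where the integer $m$ does not depend on $g$. Here $\theta_g$ is the argument of the first column of $g$.

Let $\varepsilon\in\SL(2,B)$ be a $\delta$-rotation through $\theta_g/m$. If $\delta$ is small in terms of $m$, then $\varepsilon^{-m}$ is uniformly close to the rotation through $-\theta_g$. So the upper left entry $a$ of $\varepsilon^{-m}g$ is positive at every real point of $B$. The ring $B/aB$ thus has no real points, and its dimension is at most $k+1$.

Let $q'$ be the extension of $q$ from Lemma~\ref{transfer}. Its defects are bounded independently of $g$, because the height of $B$ is. Lemmas~\ref{level} and~\ref{noZeros} bound $q'(\varepsilon^{-m}g)$. Since $\varepsilon^m$ has length at most $3m$, the value $q'(g)=q(g)$ is bounded as well.
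\end{proof}

\begin{lemma}\label{realize}
Let $\eta>0$, let $h$ be large in terms of $k$ and $\eta$, and put $n=4^h$. For every $\varphi\in\cC$ with $0\leq\varphi\leq1$ there is $\gamma\in\Gamma_n$ such that, for a suitable lift, $|\rho_\gamma-2^h\varphi|\leq2^h\eta$. Moreover, $|q(\gamma)|\leq2D_n(q)$ for every stable quasimorphism $q$ over $R$.
\end{lemma}
\begin{proof}
Let $\varepsilon$ be a $\delta$-rotation through $\varphi$ over a tower $B$ of height $h$. As $\rho$ is continuous, we can fix $\delta=\delta(\eta)$ so that at each real point of $B$ the rotation number of $\varepsilon$ is within $\eta$ of $\varphi$. Put $\gamma=\tr\varepsilon$. It is a product of three elements each of which preserves a Lagrangian. This gives the last assertion.

For $x\in X$ the algebra $B\otimes_{R,x}\RR$ is the product of $2^h$ copies of $\RR$ and an algebra that contains a square root $i$ of $-1$. Its free module of rank two splits accordingly into an orthogonal sum, and the path that defines the lift of $\varepsilon$ preserves the summands.

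At a real root of $z^4-pz^2-1$, the value of $\lambda$ on the corresponding idempotent is $1/(4z^2-2p)=1/(2\sqrt{p^2+4})>0$. So each real summand carries a positive multiple of the standard form. It contributes a number within $\eta$ of $\varphi(x)$ to $\rho_\gamma(x)$. On the remaining summand, multiplication by $i$ commutes with the path and reverses the sign of the form. That summand contributes zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $q_\mu=0$ on $\Gamma_l$. By the uniqueness in Lemma~\ref{extend}, $q_\mu=0$ on all $\Gamma_n$. Lemma~\ref{realize} gives $|\int\varphi\,d\mu|\leq\eta\|\mu\|$ for all $\eta>0$ and all $\varphi\in\cC$ with $0\leq\varphi\leq1$. Hence $\mu=0$.

Now let $q\in Q(\Gamma_l)$ and extend it by Lemma~\ref{extend}. Fix $h$ and $n=4^h\geq l$ as in Lemma~\ref{realize} for $\eta=1/8$, and put $D=D_n(q)$. Let $g\in\Gamma_n$ and $M=\osc\rho_g\geq1$. Apply that lemma to $\varphi=(\rho_g-\inf\rho_g)/M$, and put $g'=g\gamma^{-m}$ with $m=\lfloor M/2^h\rfloor$. Then $|m\rho_\gamma-M\varphi|\leq M/8+2^h$, so
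$$\osc\rho_{g'}\leq M/4+2^{h+1}+2\pi n,\qquad|q(g)-q(g')|\leq3DM.$$
If $M>M_0=4(2^{h+1}+2\pi n)$, then $\osc\rho_{g'}\leq M/2$. Repeat this until the oscillation is at most $M_0$, and then use Lemma~\ref{bounded}. We get a constant $C_0$ such that
$$|q(g)|\leq6D\osc\rho_g+C_0\quad\text{for all }g\in\Gamma_n.$$

Given $g_1,\ldots,g_r\in\Gamma_l$ and $c_1,\ldots,c_r\in\RR$, apply this to $g=\prod g_i^{\lfloor Nc_i\rfloor}$, divide by $N$ and let $N\to\infty$. The result is
$$\Bigl|\sum c_iq(g_i)\Bigr|\leq6D\osc\Bigl(\sum c_i\rho_{g_i}\Bigr).$$
So $\rho_g\mapsto q(g)$ is a well defined bounded functional on a subspace of $\cC/\RR$. By the theorems of Hahn--Banach and Riesz it is given by some $\mu\in\cM_0(Y)$, and $q=q_\mu$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{sclCor}]
By \eqref{lip}, $\operatorname{Hom}(\Gamma_l,\RR)=0$. The lower bound follows from \eqref{bavard} and \eqref{defect}, applied to differences of two point masses. By Theorem~\ref{main} and the open mapping theorem, $\|\mu\|\leq C'D(q_\mu)$ for some $C'$. Since $|q_\mu(g)|\leq\frac12\|\mu\|\osc\rho_g$, we get $\scl(g)\leq\frac14C'\osc\rho_g$.

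It remains to show that for $k=1$ one can take $C'=1/(\pi l)$. For $f\in\ZZ[x]$ let $g_1$ and $g_2$ be the orthogonal sums of $l$ copies of $\sm10f1$ and of $\sm1{-f}01$, respectively. Then $q_\mu(g_1)=q_\mu(g_2)=0$. Each block of $g_1g_2$ has trace $2-f^2$. For the natural lift, $\rho_{g_1g_2}$ equals $2l\arcsin(f/2)$ where $|f|\leq2$, and $\pm\pi l$ where $\pm f\geq2$.

Choose disjoint finite unions of nondegenerate closed intervals $K_+,K_-\subset[-\infty,+\infty]$ that carry all but $\eta$ of the positive and negative parts of $\mu$, respectively. There is $f\in\ZZ[x]$ with $\pm f\geq2$ on $K_\pm\cap\RR$: take an integer multiple of a product of linear factors with rational roots in the gaps. Then
$$D(q_\mu)\geq q_\mu(g_1g_2)\geq\pi l(\|\mu\|-4\eta).$$
Let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{ringCor}]
Let $K$ be the kernel of $\Gamma_l\to\Ep(2l,B)$. By Theorem~\ref{main} we have to decide which $q_\mu$ vanish on $K$. For $g\in K$ the function $\rho_g$ is constant on each component of $X_B$. These components are finitely many disjoint closed semialgebraic sets, so their closures in $Y$ are disjoint. This proves the second assertion.

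Suppose that $q_\mu(K)=0$. Let $\varphi\in\cC$ vanish on $X_B$, with $0\leq\varphi\leq1$. We must show that $\int\varphi\,d\mu=0$. Fix $\eta>0$. The set $\{\varphi\geq\eta\}$ lies in a closed semialgebraic set disjoint from $X_B$. By \cite[Prop.~2.6.2]{BCR} some $f\in I$ satisfies $f\geq1$ on it.

Apply Lemma~\ref{realize} over $R[s]$ to $\psi(x,s)=\varphi(x)\min(|s|,1)$. Raise the resulting element to a large power and reduce it by Proposition~\ref{stab}(a). For arbitrarily large $N$ this gives $g(s)\in\Sp(2l,R[s])$ with $\osc(\rho_g-N\psi)\leq3\eta N$. The element $g'=g(f)g(0)^{-1}$ lies in $K$. For a suitable lift, $|\rho_{g'}-N\varphi|\leq4\eta N+\pi l$. As $q_\mu(g')=0$, we conclude that $|\int\varphi\,d\mu|\leq4\eta\|\mu\|$.
\end{proof}

\section{Concluding remarks}

By \eqref{lip} and Theorem~\ref{main}, for $k\geq1$ the group $\Gamma_l$ is not boundedly generated by transvections. Nevertheless, Proposition~\ref{stab} shows that the groups $\Gamma_l$, $l\geq2$, are all coarsely equivalent with respect to the length.

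The proof of Corollary~\ref{sclCor}(2) separates two closed sets by a single polynomial. With several variables this need not be possible for unbounded sets, which is why towers were needed in Lemma~\ref{approx}. We do not know the exact value of $\scl$ in that case. The following problems are left open.

\begin{problem} For $k\geq2$ compute the norm $D(q_\mu)$ on $\cM_0(Y)$, and with it the stable commutator length of $\Gamma_l$. \end{problem}
\begin{problem} If $X_B$ has $r\geq2$ components, Corollary~\ref{ringCor} determines $Q(\Ep(2l,B))$ up to a space of dimension at most $r-1$. Must $\mu$ have mass zero on the closure of every component? \end{problem}
\begin{problem} Prove an analogue of Theorem~\ref{main} for unitary and orthogonal groups of Hermitian type. \end{problem}

\end{document}
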